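\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\newcommand\BBP{{\mathbb P}}
\newcommand\E{{\mathbb E}}
\newcommand\R{{\mathbb R}}
\newcommand\Q{{\mathbb Q}}
\newcommand\Id{{\rm Id}}
\newcommand\card{{\rm card}}
\newcommand\cA{{\mathcal A}}
\newcommand\cW{{\mathcal W}}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Remark}{Remark}[section]
\newtheorem{Comment}{Comment}[section]
\numberwithin{equation}{section}
\newcommand\beq{\begin{equation}}
\newcommand\eeq{\end{equation}}

\begin{document}

\title{Failure of the local limit theorem for left random walks that are dense in $SL_d(\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the product $A_n=\varepsilon_n\cdots\varepsilon_1$ of $n$ independent matrices of $SL_d(\R)$, $d\geq 2$, all with law $\mu$. For measures with a density, Bougerol's local limit theorem states that the law of $A_n$, multiplied by $n^{(d^2-1)/2}\sigma^{-n}$ for a suitable $\sigma<1$, converges to an absolutely continuous measure. The same has been expected when the support of $\mu$ is finite and generates a dense subgroup. We show that this is false in every dimension. We construct finite symmetric sets of rational matrices, generating a dense subgroup, such that for the uniform measure no normalization of the law of $A_n$ has a non-zero limit. For the lazy version of the walk a limit exists, but it is purely atomic and the normalization is $n^{3/2}\sigma^{-n}$, whatever the dimension.
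\end{abstract}

\section{Introduction}

Let $G=SL_d(\R)$ with $d\geq2$, and let $(\varepsilon_n)_{n\geq1}$ be an iid sequence in $G$ with law $\mu$. The left random walk is the process $A_n=\varepsilon_n\cdots\varepsilon_1$, and the law of $A_n$ is $\mu^{*n}$. The space $\R^d$ carries its euclidean norm, and matrices carry the corresponding operator norm. We call $\mu$ \emph{dense} if the semi-group generated by its support is dense in $G$. A dense measure is strongly irreducible and proximal.

Under these two algebraic conditions, the behavior of $\log\|A_n\|$ and $\log\|A_nx\|$ near their means is well understood. The law of large numbers is due to Furstenberg and Kesten \cite{FK}. Under an exponential moment, Le Page \cite{LP} obtained the central limit theorem, the Berry--Esseen theorem and the local limit theorem for $\log\|A_nx\|$; for the local limit theorem for $\log\|A_n\|$, see Grama, Quint and Xiao \cite{GQX}. Benoist and Quint \cite{BQ} showed that a moment of order $2$ is enough for the central limit theorem. Cuny, Dedecker, Merlev\`ede and Peligrad \cite{CDMP} proved Berry--Esseen bounds under polynomial moments, with the rate $n^{-1/2}$ under a moment of order $4$; see also Cai, Shao, Xiao and Zhang \cite{CSXZ}. None of these theorems requires any regularity of $\mu$. They take the same form for a finitely supported measure as for a measure with a density.

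It is natural to ask whether this remains true for the law of the matrix $A_n$ itself. The \emph{local limit problem} (see the survey \cite{Br04}) asks for positive numbers $a_n$ such that $a_n\mu^{*n}$ converges vaguely to a non-zero Radon measure, and for a description of the limit. Bougerol \cite{Bo} solved it in 1981 under a regularity assumption. If, for instance, $\mu$ is symmetric and has a continuous density with compact support, then for every continuous $f$ with compact support,
\beq\label{bougerol}
\lim_{n\to\infty} n^{(d^2-1)/2}\,\sigma^{-n}\,\E f(A_n)=\int_G f(g)\psi(g)\,dg\,.
\eeq
Here $dg$ is a Haar measure, $\psi$ is a positive continuous function, and $\sigma<1$ is the spectral radius of the convolution by $\mu$ on ${\mathbb L}^2(G)$.

On several other classes of groups the regularity assumption is known to be superfluous, and may be replaced by an aperiodicity assumption on the support. This is the case for compact groups (Kawada and It\^o \cite{KI}), for $\R^d$ (Stone \cite{St}), for centered walks on the Heisenberg group (Breuillard \cite{Br05}), and for euclidean isometries acting on $\R^d$ (Varj\'u \cite{Va}). Accordingly, Bougerol's theorem has been expected to hold for dense finitely supported measures; see the introduction of Kogler \cite{Ko}. That paper is the closest earlier work. It reduces the analogue of \eqref{bougerol} on the symmetric space $G/SO(d)$ to the quasi-compactness of a transfer operator. Building on Bourgain \cite{Bou} and on Boutonnet, Ioana and Salehi Golsefidy \cite{BIS}, it verifies quasi-compactness for Diophantine measures supported close to the identity, and so gives the first finitely supported examples. As far as we know, the general case has remained open, even for $d=2$.

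\smallskip

We answer the question in the negative. For every $d\geq2$, we construct a finite symmetric set $S\subset SL_d(\Q)$ whose uniform measure $\mu$ is dense and has the following properties.
\begin{itemize}
\item There is no sequence $(a_n)$ for which $a_n\mu^{*n}$ converges vaguely to a non-zero Radon measure, although $S$ lies in no coset of a proper closed subgroup.
\item Adding a mass at the identity restores convergence, but not \eqref{bougerol}. The power of $n$ is $3/2$ instead of $(d^2-1)/2$, and the limit is purely atomic. In particular, conditionally on being in a fixed large ball, $A_n$ is \emph{equal} to the identity with a probability that does not tend to $0$.
\end{itemize}

Both statements come from a counting estimate. The group generated by $S$ is free. Writing $\card(S)=q+1$, it has about $q^n$ elements of length $n$, and we prove that at most $O(q^{(1/2-c)n})$ of them lie in a given bounded subset of $G$, for some $c>0$. The exponent $1/2$ is the threshold in the cogrowth formula of Grigorchuk \cite{Gr}. Below it, the non-trivial ways of returning to a bounded set cannot compete with the cancellations $ss^{-1}=\Id$.

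Three known ideas enter the proof. Dense free subgroups are obtained by playing ping-pong over another local field, as in Tits \cite{Ti} and Breuillard and Gelander \cite{BG}. Cancellations in a word are located by a deterministic variant of the pivotal times of Gou\"ezel \cite{Go}, which were adapted to matrices by P\'eneau \cite{Pe}. Finally, distinct words in rational matrices are exponentially separated, a fact used in a related context by Gamburd, Jakobson and Sarnak \cite{GJS}. Pivotal times alone lead to the exponent $1/2$. The main new step is an induction on nested conjugations, which turns exponential separation into a smaller exponent (see Comment \ref{comment}).

\smallskip

Section \ref{results} contains the construction and the statements, and Section \ref{proofs} their proofs. Three lemmas of linear algebra are collected in Section \ref{TL}.

We write $a_n\ll b_n$ if $a_n/b_n$ is bounded uniformly in $n$. The canonical basis of $\R^d$ is $(e_i)$ and its dual basis is $(e_i^*)$. If $v$ is a vector and $\ell$ a linear form, $v\ell$ is the matrix of $x\mapsto\ell(x)v$. The traceless part of a matrix $M$ is $M^0=M-d^{-1}({\rm tr}\,M)\Id$, so that $\|M^0\|\leq2\|M\|$.

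\section{Local limit theorems}\label{results}

Fix $d\geq2$ and put $N=4d^2$. Given $m\geq1$ and $U_1,\ldots,U_m\in GL_d(\Q)$, define
\[
g_0={\rm diag}\left(\frac15\begin{pmatrix}3&-4\\4&3\end{pmatrix},1,\ldots,1\right),\qquad
g_i=U_i\,{\rm diag}(5,1,\ldots,1,5^{-1})\,U_i^{-1}\quad(1\leq i\leq m),
\]
where the entries equal to $1$ are absent if $d=2$. For an integer $k\geq1$, let
\[
S=\{g_i^{k},g_i^{-k}:0\leq i\leq m\},\qquad S_*=\{g_i^{k},g_i^{-k}:1\leq i\leq m\},\qquad q=2m+1\,.
\]
The elements of $S$ are called \emph{letters}, and $\Gamma$ is the group they generate. To each $s\in S_*$ we attach its dominant right and left eigenvectors, which do not depend on $k$:
\[
(v_s,\ell_s)=(U_ie_1,\,e_1^*U_i^{-1})\ \text{ if }s=g_i^k,\qquad (v_s,\ell_s)=(U_ie_d,\,e_d^*U_i^{-1})\ \text{ if }s=g_i^{-k}.
\]
Note that $\ell_s(v_{s^{-1}})=0$. We say that $U_1,\ldots,U_m$ are \emph{in general position} if:
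\begin{itemize}
\item[(G1)] for $s,s'\in S_*$, we have $\ell_s(e_1)\neq0$, $e_1^*(v_s)\neq0$, and $\ell_s(v_{s'})\neq0$ unless $s'=s^{-1}$;
\item[(G2)] for every non-scalar real matrix $M$, there is a set $\cA\subset S_*$ of at most $N$ letters such that $\ell_s(Mv_{s'})\neq0$ for all $s,s'\in S_*\setminus\cA$.
\end{itemize}
By Lemma \ref{generic}, this holds for all $(U_1,\ldots,U_m)$ outside a proper algebraic subset. Our standing assumption is:
\begin{itemize}
\item[(H)] $m\geq m_0(d)$, the matrices $U_1,\ldots,U_m$ are in general position, and $k\geq k_0(U_1,\ldots,U_m)$.
\end{itemize}
The finite thresholds $m_0$ and $k_0$ are given by the proofs.

Let $\mu_0$ be the uniform measure on $S$. For $\alpha\in[0,1[$, put
\[
\mu_\alpha=\alpha\,\delta_{\Id}+(1-\alpha)\mu_0\,,\qquad \rho=\frac{2\sqrt q}{q+1}\,,\qquad\sigma_\alpha=\alpha+(1-\alpha)\rho\,.
\]
Denote by $|\gamma|$ the word length of $\gamma\in\Gamma$ with respect to $S$, and define
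\beq\label{defphi}
\varphi(\gamma)=\Big(1+\frac{q-1}{q+1}|\gamma|\Big)q^{-|\gamma|/2},\qquad
\nu_j=\sum_{|\gamma|\equiv j\ ({\rm mod}\ 2)}\varphi(\gamma)\,\delta_\gamma\,.
\eeq
Finally, let ${\mathcal F}$ be the set of Borel functions $f$ on $G$ such that $|f(g)|\leq\|g\|^{-1}$ for all $g$. Every bounded Borel function with compact support is a multiple of an element of ${\mathcal F}$.

\begin{Theorem}\label{thmLLT}
Assume {\rm (H)}. Then $\Gamma$ is dense in $G$, and $\sum_{\gamma\in\Gamma}\varphi(\gamma)\|\gamma\|^{-1}<\infty$, so that $\nu_0$ and $\nu_1$ are purely atomic Radon measures. Let $A_n$ be the left random walk of law $\mu_\alpha$. There is a constant $c_\alpha>0$ such that, if $\alpha\in\,]0,1[$,
\beq\label{LLTlazy}
\sup_{f\in{\mathcal F}}\Big|n^{3/2}\sigma_\alpha^{-n}\,\E f(A_n)-c_\alpha\int f\,d(\nu_0+\nu_1)\Big|\ll\frac1n\,,
\eeq
and, if $\alpha=0$,
\beq\label{LLTsimple}
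\sup_{f\in{\mathcal F}}\Big|n^{3/2}\rho^{-n}\,\E f(A_n)-c_0\int f\,d\nu_n\Big|\ll\frac1n\,.
\eeq
\end{Theorem}

\begin{Corollary}\label{cor}
Assume {\rm (H)}.
\begin{itemize}
\item[(i)] The measure $\mu_0$ is symmetric, finitely supported and dense, and its support lies in no coset of a proper closed subgroup of $G$. Nevertheless, there is no positive sequence $(a_n)$ such that $a_n\mu_0^{*n}$ converges vaguely to a non-zero Radon measure.
\item[(ii)] For $\alpha\in\,]0,1[$ and $R\geq1$, the probability $\BBP\big(A_n=\Id\ \big|\ \|A_n\|\leq R\big)$ has a positive limit.
\item[(iii)] For $\alpha\in[0,1[$, the convolution by $\mu_\alpha$ on ${\mathbb L}^2(G)$ has norm $\sigma_\alpha$.
\end{itemize}
\end{Corollary}

\begin{Remark}
By Item (iii), the exponential factor in Theorem \ref{thmLLT} is the one predicted by \eqref{bougerol}. What fails is the nature of the limit and, for $d\geq3$, the power of $n$. The image of an atomic measure is atomic, so the analogue of \eqref{bougerol} on $G/SO(d)$ fails as well.
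\end{Remark}

\begin{Remark}
These walks are strongly irreducible and proximal and have bounded steps, so $\log\|A_n\|$ satisfies the Berry--Esseen theorem with the rate $n^{-1/2}$ by \cite{CDMP}. On the other hand, for $\alpha>0$, \eqref{LLTlazy} gives $\BBP(\log\|A_n\|\leq y)\sim n^{-3/2}\sigma_\alpha^nF(y)$ for $y\geq0$, where $F$ is a pure jump function with a dense set of jumps.
\end{Remark}

Theorem \ref{thmLLT} will be deduced from the following estimate.

\begin{Theorem}\label{thmcount}
Assume {\rm (H)}. Then $g_0^k,\ldots,g_m^k$ freely generate $\Gamma$, and $\Gamma$ is dense in $G$. Moreover, for all $n\geq0$ and $R\geq1$,
\beq\label{count}
\card\{\gamma\in\Gamma:|\gamma|=n,\ \|\gamma\|\leq R\}\leq2\sqrt R\ q^{(\frac12-\frac1{300})n}\,.
\eeq
\end{Theorem}

\begin{Remark}
Some Diophantine input is unavoidable. Replace $g_0^k$ by the rotation of angle $\theta$ in the plane $(e_1,e_2)$. If $\theta\in\pi\Q$, the generators satisfy a relation. By Kesten's theorem \cite{Ke}, the return probabilities to $\Id$ then decay at an exponential rate larger than $\rho$, so the convolution by $\mu_0$ on ${\mathbb L}^2(G)$ has norm larger than $\rho$. This norm is lower semi-continuous in $\theta$. Hence Item (iii) of Corollary \ref{cor} is false for an open dense set of angles.
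\end{Remark}

The number $m_0(d)$ given by the proof is very large, and we have not tried to reduce it. We do not treat other simple Lie groups, and we do not characterize the dense measures for which \eqref{bougerol} holds. The examples suggest comparing the spectral radius of $\mu$ on ${\mathbb L}^2(G)$ with its spectral radius on $\ell^2(\Gamma)$: here the two are equal.

\section{Proofs}\label{proofs}

\subsection{Proof of Theorem \ref{thmcount}}

\noindent{\it Step 0. Notation.} Put $\lambda=5^k$ and $t=g_0^k$. In this subsection and in Section \ref{TL}, the constants $C,L,\eta$ and those implicit in $O(\cdot)$ may depend on $d$, $m$ and the $U_i$, but never on $k$. We take $k$ large with respect to them, and in particular $\lambda\geq q^4$. The lower bounds imposed on $q$ depend only on $d$.

For $s\in S_*$ and any matrix $X$,
\beq\label{leading}
s=\lambda\,v_s\ell_s+O(1)\,,\qquad sXs^{-1}=\lambda^2\,\ell_s(Xv_{s^{-1}})\,v_s\ell_{s^{-1}}+O(\lambda\|X\|)\,.
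\eeq
Let $\eta>0$ be the constant of Lemma \ref{dichotomy}. We say that a letter $s\in S_*$ is \emph{regular} for $h\in G$ if
\beq\label{regular}
\|h\|\leq2\,,\qquad\|h^{-1}\|\leq2\qquad\text{and}\qquad\|s\,h^0s^{-1}\|\geq\eta\lambda^2\|h^0\|\,.
\eeq
Lemma \ref{dichotomy} also provides, for each $h\in G$, a set $\cA(h)\subset S_*$ of at most $N$ \emph{exceptional} letters.

A word $w=s_1\cdots s_n$ in the letters is \emph{reduced} if $s_{i+1}\neq s_i^{-1}$ for all $i$. We use the same notation for a word and for the product of its letters. Two positions $i<j$ form a \emph{regular pair} of $w$ if $s_i\in S_*$, $s_j=s_i^{-1}$, and $s_i$ is regular for $s_{i+1}\cdots s_{j-1}$. A \emph{bracketing} of $w$ is a set of regular pairs such that, of any two of the intervals $[i,j]$, either one lies in the interior of the other or the two are disjoint.

A bracketing has at most $n/2$ pairs. We count separately the words that have a bracketing with nearly $n/2$ pairs and those that do not.

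\medskip

\noindent{\it Step 1. The group $\Gamma$ is free and dense.} We first regard the letters as matrices over $\Q_5$, where $|\lambda^{-1}|_5=5^k$. Each letter $x$ can be written
\[
x=\beta_x\big(v'_x\ell'_x+O(5^{-k})\big)\,,\qquad|\beta_x|_5=5^k,
\]
with $v'_x$ and $\ell'_x$ independent of $k$. For $x\in S_*$, take $(v'_x,\ell'_x)=(v_{x^{-1}},\ell_{x^{-1}})$. For $x=t^{\pm1}$, let ${\rm i}\in\Q_5$ be a square root of $-1$. The two non-trivial eigenvalues of $g_0$ are $(2\pm{\rm i})^2/5$. Since $2+{\rm i}$ and $2-{\rm i}$ have product $5$ and sum $4$, these eigenvalues have absolute values $5$ and $1/5$. We take for $v'_x\ell'_x$ the appropriate one of the two spectral projections $\frac12(e_1\mp{\rm i}e_2)(e_1^*\pm{\rm i}e_2^*)$.

By (G1), and because $v_s$ and $\ell_s$ are rational while ${\rm i}$ is not, we have $\ell'_x(v'_y)\neq0$ whenever $y\neq x^{-1}$. Apply Lemma \ref{chain} over $\Q_5$, with all $h_j$ equal to $\Id$. For $k$ large, it shows that every non-empty reduced word has $5$-adic norm larger than $1$. Hence $\Gamma$ is free on $g_0^k,\ldots,g_m^k$.

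Let ${\mathfrak h}\subset{\mathfrak{sl}}_d(\R)$ be the Lie algebra of the closure of $\Gamma$ in $G$. Since $t$ is a rotation of infinite order, ${\mathfrak h}$ contains some $X\neq0$. For $s\in S_*$, the matrices $\lambda^{-2j}s^jXs^{-j}$ belong to ${\mathfrak h}$ and converge, as $j\to\infty$, to $\ell_s(Xv_{s^{-1}})\,v_s\ell_{s^{-1}}$. By (G2), it follows that $v_s\ell_{s^{-1}}\in{\mathfrak h}$ for all but at most $2N$ letters $s\in S_*$. If ${\mathfrak h}\neq{\mathfrak{sl}}_d(\R)$, there is a traceless matrix $M\neq0$ orthogonal to ${\mathfrak h}$ for the trace form. Then $\ell_{s^{-1}}(Mv_s)=0$ for all but at most $2N$ letters. This contradicts (G2) as soon as $2m>4N$. So ${\mathfrak h}={\mathfrak{sl}}_d(\R)$, and $\Gamma$ is dense because $G$ is connected.

We record a consequence of freeness. There is an integer $C$ such that $C\lambda x$ has integer entries for every letter $x$. Also $-\Id\notin\Gamma$, since $\Gamma$ has no torsion. If $w\neq w'$ are reduced words of the same length $n\geq1$, the matrices $w-w'$ and $w\pm\Id$ are therefore non-zero and have entries in $(C\lambda)^{-n}{\mathbb Z}$. Hence, for $k$ large,
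\beq\label{separation}
\|w-w'\|>2\lambda^{-2n}\qquad\text{and}\qquad\|w\pm\Id\|>\lambda^{-2n}\,.
\eeq

\medskip

\noindent{\it Step 2. Words with few regular pairs.} Let $b\geq0$ be real and $R\geq1$. We show that the number of words $w$ of length $n$ with $\|w\|\leq R$, all of whose bracketings have at most $b$ pairs, is at most
\beq\label{few}
(2N+5)^{2n}\,q^{b}\,\sqrt R\,.
\eeq

We read $w$ from left to right. At each stage, the part already read is written as
\[
h_0\,x_1\,h_1\cdots x_p\,h_p\,,
\]
where $x_1,\ldots,x_p$ are letters of $S_*$, called \emph{pivots}, and $h_0,\ldots,h_p$ are possibly empty words, called \emph{gaps}. Initially $p=0$ and $h_0$ is empty. Let $y$ be the next unread letter, if there is one. We perform the first of the following moves that applies, and we stop when none does.
\begin{itemize}
\item[(M1)] If $y\in\{t,t^{-1}\}\cup\cA(h_p)$, read $y$ and replace $h_p$ by $h_py$.
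\item[(M2)] If $p\geq1$ and $x_p\in\cA(h_p)$, merge $h_{p-1}x_ph_p$ into a single gap. No letter is read.
\item[(M3)] If $p\geq1$, $y=x_p^{-1}$ and $x_p$ is regular for $h_p$, read $y$ and merge $h_{p-1}x_ph_py$ into a single gap.
\item[(M4)] If there is an unread letter $y$, read it, make it the pivot $x_{p+1}$, and let $h_{p+1}$ be empty.
\end{itemize}
Exactly $n$ moves read a letter. Each move (M2) removes a pivot, so there are at most $2n$ moves in all. After a move (M3), the pair it created lies inside a gap forever. Thus the pairs created by (M3) form a bracketing, and there are at most $b$ of them.

Consider the final decomposition $w=h_0x_1h_1\cdots x_ph_p$, and suppose that $p\geq1$. The gap to the left of a pivot does not change as long as the pivot survives. Since (M1)--(M3) did not apply when $x_{j+1}$ became a pivot, we have
\[
x_{j+1}\notin\cA(h_j)\quad(0\leq j<p),\qquad x_j\notin\cA(h_j)\quad(1\leq j<p),
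\]
and, for $1\leq j<p$, the pivots $x_j$ and $x_{j+1}$ do not form a regular pair. Since (M2) does not apply at the end, we also have $x_p\notin\cA(h_p)$. Lemma \ref{dichotomy} then gives
\[
\|h_0v_{x_1}\|\geq\eta\|h_0\|\,,\qquad|\ell_{x_j}(h_jv_{x_{j+1}})|\geq\eta\|h_j\|\quad(1\leq j<p),\qquad\|\ell_{x_p}h_p\|\geq\eta\|h_p\|\,.
\]
All elements of $G$ have norm at least $1$. So \eqref{leading} and Lemma \ref{chain} yield $\|w\|\geq(\eta/2)^{p+1}\lambda^p\geq\lambda^{p/2}$ for $k$ large. As $\lambda\geq q^4$, we get
\beq\label{fewpivots}
q^p\leq\sqrt R\,,
\eeq
which is also true if $p=0$.

Now fix an ordering of $S$, and keep a \emph{record} of the successive moves. For (M1), the record includes the rank of $y$ in $\{t,t^{-1}\}\cup\cA(h_p)$. For (M2), it includes the rank of $x_p$ in $\cA(h_p)$. For (M3) and (M4), it gives only the type of the move. A record is a string of at most $2n$ symbols from an alphabet of size $2N+4$, so there are at most $(2N+5)^{2n}$ records.

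The word $w$ is determined by its record, by the pivots removed in the moves (M3), and by the final pivots. Indeed, these data determine all the gaps at every stage, by induction on the number of moves: in (M1) and (M2), the letter that enters a gap is identified by its rank in a set that depends only on the gap $h_p$, which is already known. Since $\card(S_*)\leq q$, each record corresponds to at most $q^{b+p}$ words. With \eqref{fewpivots}, this proves \eqref{few}.

\medskip

\noindent{\it Step 3. Words with many regular pairs.} A \emph{shape} is a non-empty string $\tau$ of dots and well-matched parentheses. Let $b(\tau)$ be its number of pairs of parentheses, $u(\tau)$ its number of dots, and $n(\tau)=2b(\tau)+u(\tau)$ its length. Let $\cW(\tau)$ be the set of reduced words of length $n(\tau)$ in which every pair of matched parentheses of $\tau$ marks a regular pair. No condition is imposed at the dots. Every bracketing is described by a shape. If $\tau$ has no dot, then $\cW(\tau)$ is empty, because an innermost pair would give a subword $ss^{-1}$.

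We claim that for every shape $\tau$, every real $d\times d$ matrix $g$ and every real number $D\leq4n(\tau)$,
\beq\label{many}
\card\{w\in\cW(\tau):\|w-g\|\leq\lambda^{-D}\}\leq q^{\Phi(\tau,D)},
\eeq
where
\[
\Phi(\tau,D)=\frac89\,b(\tau)+4u(\tau)-2-\frac D9\,.
\]

Call $\tau$ a \emph{block} if it is a single dot or if its first and last symbols are matched parentheses. Every shape is a concatenation of blocks. By \eqref{leading} and \eqref{regular}, for $k$ large,
\beq\label{block}
\|w\|\leq\lambda^3\quad\text{and}\quad\|w^{-1}\|\leq\lambda^3\qquad\text{whenever $\tau$ is a block and }w\in\cW(\tau)\,.
\eeq
We prove \eqref{many} by induction on $n=n(\tau)$. We write $b=b(\tau)$ and $u=u(\tau)$, and we may assume that $u\geq1$.

\smallskip

{\it Case 1: $D\geq2n$.} By \eqref{separation}, there is at most one word to count. Since $D\leq8b+4u$, we have $\Phi(\tau,D)\geq\frac{32}9u-2>0$, and \eqref{many} holds. In the remaining cases we assume that $D<2n$.

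\smallskip

{\it Case 2: $\tau$ is a single dot.} There are at most $q+1$ words, and $\Phi(\tau,D)\geq16/9$.

\smallskip

{\it Case 3: $\tau$ has at least two blocks.} One of its two extreme blocks has length at most $n/2$. Suppose that it is the first one, the other case being symmetric. Write $\tau=\tau_1\tau_2$, where $\tau_1$ is this block, and accordingly $w=w_1w_2$. By \eqref{block} and the induction hypothesis with $g=0$, there are at most $q^{\Phi(\tau_1,-3)}$ choices for $w_1$. Given $w_1$, \eqref{block} shows that
\[
\|w_2-w_1^{-1}g\|\leq\lambda^{-(D-3)}\,.
\]
Since $D-3<2n\leq4n(\tau_2)$, there are at most $q^{\Phi(\tau_2,D-3)}$ choices for $w_2$. We conclude by noting that
\[
\Phi(\tau_1,-3)+\Phi(\tau_2,D-3)=\Phi(\tau,D)-2+\frac23\,.
\]

\smallskip

{\it Case 4: $\tau$ is a shape $\tau'$ enclosed in parentheses.} Here $n\geq3$, and $w=shs^{-1}$ with $h\in\cW(\tau')$ and $s$ regular for $h$. Note that
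\[
w^0=sh^0s^{-1}\qquad\text{and}\qquad\|w^0-g^0\|\leq2\lambda^{-D}\,.
\]
Let $L\geq2$ be a constant, to be chosen below. We distinguish two subcases, according to the distance from the target $g$ to the scalar matrices.

\smallskip

{\it Case 4a: $\|g^0\|\leq L\lambda^{-D}$.} By \eqref{regular},
\[
\|h^0\|\leq\eta^{-1}\lambda^{-2}\|w^0\|\leq(L+2)\,\eta^{-1}\lambda^{-D-2}\,.
\]
Every eigenvalue of $h$ is within $\|h^0\|$ of $a=d^{-1}{\rm tr}\,h$, and the moduli of the eigenvalues have product $1$. Hence $\big||a|-1\big|\leq\|h^0\|$, and so $\|h\mp\Id\|\leq2\|h^0\|$ for one choice of sign. For $k$ large, this gives
\[
\|h\mp\Id\|\leq\lambda^{-(D+3/2)}\,.
\]
If $D+3/2>4n(\tau')$, no such $h$ exists, by \eqref{separation}. Otherwise we apply the induction hypothesis with the two targets $\pm\Id$. There are at most $q$ choices for $s$, so the number of words is at most
\[
2q\cdot q^{\Phi(\tau',D+3/2)}=2q^{-1/18}\,q^{\Phi(\tau,D)}\leq q^{\Phi(\tau,D)}\,,
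\]
provided that $q\geq2^{18}$.

\smallskip

{\it Case 4b: $\|g^0\|>L\lambda^{-D}$.} We show that $s$ is then determined by $g$. Let $\Delta_s$ be the line of matrices spanned by $v_s\ell_{s^{-1}}$. By \eqref{leading} and \eqref{regular},
\[
{\rm dist}(w^0,\Delta_s)\leq C\lambda\|h^0\|\leq C\eta^{-1}\lambda^{-1}\|w^0\|\,.
\]
Since $\|w^0-g^0\|\leq2L^{-1}\|g^0\|\leq\|g^0\|$, it follows that
\beq\label{nearline}
{\rm dist}\Big(\frac{g^0}{\|g^0\|},\Delta_s\Big)\leq\frac2L+\frac{2C}{\eta\lambda}\,.
\eeq
By (G1), the form $\ell_{s^{-1}}$ vanishes on $v_s$ and on no other $v_{s'}$. So the lines $\Delta_s$, $s\in S_*$, are pairwise distinct, and they do not depend on $k$. We choose $L$, and then $k$, so large that no matrix of norm $1$ can satisfy \eqref{nearline} for two different letters.

For the only possible letter $s$, we have $\|h-s^{-1}gs\|\leq\lambda^{-(D-3)}$ when $k$ is large. Moreover $D-3<2n-3\leq4n(\tau')$, because $n\geq3$. By induction, the number of words is at most
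\[
q^{\Phi(\tau',D-3)}=q^{\Phi(\tau,D)-5/9}\,.
\]
This completes the proof of \eqref{many}.

\begin{Comment}\label{comment}
A word $x_1\cdots x_j\,h\,x_j^{-1}\cdots x_1^{-1}$ is bounded for \emph{all} choices of the $x_i$ when $h$ is close enough to the identity. This is how the count could reach $q^{n/2}$. The bound \eqref{separation} only limits $j$ to a constant multiple of the length of $h$. Used alone, it would lose a constant factor in the saving at each level of nesting. This is why \eqref{many} is stated for an arbitrary target $g$ and an arbitrary precision $D$. Each free choice of a conjugating letter increases the precision required of the inner word (Case 4a). The induction shows that this precision is always paid for, either by letters that are forced (Case 4b) or by uniqueness (Case 1).
\end{Comment}

\noindent{\it Step 4. Conclusion.} Let $n\geq1$, the case $n=0$ being trivial. By Step 1, the left-hand side of \eqref{count} is the number of reduced words $w$ of length $n$ with $\|w\|\leq R$.

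Consider first those that belong to some $\cW(\tau)$ with $u(\tau)\leq n/144$. There are at most $3^n$ shapes of length $n$. We apply \eqref{many} with $g=0$ and $D=-\log R/\log\lambda$. Since $b(\tau)\leq n/2$ and $q^{-D/9}\leq\sqrt R$, the number of these words is at most
\[
3^n\,q^{\frac49n+\frac1{36}n}\sqrt R=3^n\,q^{(\frac12-\frac1{36})n}\sqrt R\,.
\]
For each of the other words, every bracketing has at most $n/2-n/288$ pairs. By \eqref{few}, their number is at most
\[
(2N+5)^{2n}\,q^{(\frac12-\frac1{288})n}\sqrt R\,.
\]
Choose $m_0(d)$ so that $q^{\frac1{288}-\frac1{300}}\geq(2N+5)^2$ for $m\geq m_0(d)$. This implies all the earlier conditions on $m$. Each of the two numbers above is then at most $\sqrt R\,q^{(\frac12-\frac1{300})n}$, which proves \eqref{count}. \qed

\subsection{Proof of Theorem \ref{thmLLT}}

Splitting the values of $\|\gamma\|$ into dyadic intervals, we deduce from \eqref{count} that
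\[
\sum_{|\gamma|=n}\|\gamma\|^{-1}\ll q^{(\frac12-\frac1{300})n}\,.
\]
In view of \eqref{defphi}, this gives
\beq\label{summable}
\sum_{\gamma\in\Gamma}(1+|\gamma|^2)\,\varphi(\gamma)\,\|\gamma\|^{-1}<\infty\,.
\eeq

Since $\Gamma$ is free, $\mu_0$ is the law of a step of the simple random walk on a free group with $m+1$ generators. We recall the spectral representation of this walk (see \cite{Ke} and \cite{FP}). For every $\gamma\in\Gamma$,
\beq\label{spectral}
\mu_\alpha^{*n}(\gamma)=\int_{-\rho}^{\rho}\big(\alpha+(1-\alpha)x\big)^nP_{|\gamma|}(x)\,K(dx)\,,
\eeq
where
\[
K(dx)=\frac{(q+1)\sqrt{\rho^2-x^2}}{2\pi(1-x^2)}\,dx\,.
\]
Here $P_j$ is a polynomial of degree $j$, with $P_j(-x)=(-1)^jP_j(x)$, and
\[
\max_{|x|\leq\rho}|P_{|\gamma|}(x)|=P_{|\gamma|}(\rho)=\varphi(\gamma)\,.
\]
By Markov's inequality for the derivative of a polynomial,
\beq\label{markov}
|P_{|\gamma|}(x)-\varphi(\gamma)|\leq\rho^{-1}|\gamma|^2\varphi(\gamma)\,(\rho-x)\qquad\text{for }|x|\leq\rho\,.
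\eeq

Let $I_n(\gamma)$ be the part of the integral \eqref{spectral} taken over $[0,\rho]$. Near $\rho$, the density of $K$ is $\sqrt{\rho-x}$ times a smooth positive function. Laplace's method therefore gives a constant $\kappa_\alpha>0$ such that
\begin{gather*}
\Big|n^{3/2}\sigma_\alpha^{-n}\int_0^\rho\big(\alpha+(1-\alpha)x\big)^nK(dx)-\kappa_\alpha\Big|\ll\frac1n\,,\\
n^{3/2}\sigma_\alpha^{-n}\int_0^\rho(\rho-x)\big(\alpha+(1-\alpha)x\big)^nK(dx)\ll\frac1n\,.
\end{gather*}
With \eqref{markov}, we obtain, uniformly in $\gamma$,
\beq\label{pointwise}
\big|n^{3/2}\sigma_\alpha^{-n}I_n(\gamma)-\kappa_\alpha\varphi(\gamma)\big|\ll\frac{(1+|\gamma|^2)\,\varphi(\gamma)}n\,.
\eeq

If $\alpha>0$, the part of \eqref{spectral} taken over $[-\rho,0]$ is bounded in absolute value by $\varphi(\gamma)\tilde\sigma^n$, where $\tilde\sigma=\max\big(\alpha,(1-\alpha)\rho-\alpha\big)<\sigma_\alpha$. So \eqref{pointwise} remains true with $\mu_\alpha^{*n}(\gamma)$ in place of $I_n(\gamma)$. Multiplying by $\|\gamma\|^{-1}$, summing over $\gamma$ and using \eqref{summable}, we get \eqref{LLTlazy} with $c_\alpha=\kappa_\alpha$.

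If $\alpha=0$, then $\mu_0^{*n}(\gamma)=\big(1+(-1)^{n+|\gamma|}\big)I_n(\gamma)$. The same summation gives \eqref{LLTsimple} with $c_0=2\kappa_0$. \qed

\subsection{Proof of Corollary \ref{cor}}

(i) The elements of even length form a subgroup of index $2$ of $\Gamma$. It is dense because $\Gamma$ is dense and $G$ is connected. It is generated by the products $s^{-1}s'$ with $s,s'\in S$, so $S$ lies in no coset of a proper closed subgroup. It also follows that $\nu_0$ and $\nu_1$ have full support.

Suppose that $a_n\mu_0^{*n}$ converges vaguely to a Radon measure $\nu\neq0$. Choose a continuous $f\geq0$ with compact support such that $\int f\,d\nu>0$. Applying \eqref{LLTsimple} to $f$, we see that $a_n\rho^nn^{-3/2}$ has a positive finite limit along the even integers, and another along the odd integers. Hence $\nu$ is a positive multiple of both $\nu_0$ and $\nu_1$. This is impossible, since these two measures are mutually singular.

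\smallskip

(ii) By \eqref{LLTlazy}, the limit is $\big(\sum_{\|\gamma\|\leq R}\varphi(\gamma)\big)^{-1}$, which is positive.

\smallskip

(iii) Let $T$ be the convolution by $\mu_\alpha$, a self-adjoint operator on ${\mathbb L}^2(G)$. Let $f$ be continuous with compact support. Then $\langle T^{2n}f,f\rangle=\E F(A_{2n})$, where $F(g)=\int f(g^{-1}x)\overline{f(x)}\,dx$ is bounded and has compact support. By Theorem \ref{thmLLT}, $\langle T^{2n}f,f\rangle\ll\sigma_\alpha^{2n}$, so the spectral measure of $f$ is carried by $[-\sigma_\alpha,\sigma_\alpha]$. Such functions $f$ are dense in ${\mathbb L}^2(G)$, and therefore $\|T\|\leq\sigma_\alpha$. For $f\geq0$ we have $\langle T^{2n}f,f\rangle\geq\BBP(A_{2n}=\Id)\|f\|_2^2$, which gives the reverse inequality. \qed

\section{Technical lemmas}\label{TL}

\begin{Lemma}\label{generic}
For every $m\geq1$, conditions {\rm (G1)} and {\rm (G2)} hold for all $(U_1,\ldots,U_m)$ outside a proper algebraic subset of $GL_d(\R)^m$. In particular, they hold for some $U_1,\ldots,U_m\in GL_d(\Q)$.
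\end{Lemma}

\noindent{\bf Proof of Lemma \ref{generic}.} We regard the letters $g_i^{\pm k}$ as formal symbols, and call $i$ the \emph{index} of the letter. To a pair $\pi=(s,s')$ of letters of $S_*$, attach the linear form $f_\pi(M)=\ell_s(Mv_{s'})$ on the space of matrices. Its coefficients are rational functions of the one or two matrices $U_i$ involved. Call $\pi$ an \emph{inverse pair} if $s'=s^{-1}$. In that case $f_\pi(\Id)=0$.

We first observe that, given a pair $\pi$ and a non-scalar matrix $M$, the matrices $U_i$ involved can be chosen so that $f_\pi(M)\neq0$. If $\pi$ is not an inverse pair, the same is true for every $M\neq0$. This is clear if the two indices differ, and also if $s=s'$ and $M$ is scalar. In the remaining case, $s$ and $s'$ have the same index $i$ and $M$ is not scalar. Pick a vector $v$ such that $Mv\notin\R v$, and choose $U_i$ so that $v_{s'}=v$ and $v_{s'^{-1}}=Mv-v$. Then $Mv_{s'}=v_{s'}+v_{s'^{-1}}$, and $f_\pi(M)=1$.

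In particular, none of the quantities in (G1) vanishes identically. Consider also the array of the coefficients of all the forms $f_\pi$, and those of its minors that do not vanish identically. Choose $(U_1,\ldots,U_m)$ outside the zero sets of these finitely many rational functions. Then (G1) holds, and every family of forms $f_\pi$ has the largest rank that it can have for any choice of the $U_i$.

Let $\pi_1,\ldots,\pi_{d^2}$ be pairs such that no index occurs in two of them. We claim that every common zero of the forms $f_{\pi_j}$ is scalar. To see this, let the $U_i$ vary, and choose the forms one after the other. As long as their common kernel contains a non-scalar matrix, the observation allows us to lower its dimension with the next form. So any $d^2-1$ of the forms can be given a common kernel of dimension at most $1$. If all the pairs are inverse pairs, the largest rank is therefore $d^2-1$, and the corresponding kernel is $\R\,\Id$. Otherwise, we treat last a pair that is not an inverse pair, and we find that the largest rank is $d^2$. This proves the claim.

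Now let $M$ be non-scalar. Take a maximal family of pairs $\pi$ such that $f_\pi(M)=0$ and no index occurs in two of them. By the claim, it has fewer than $d^2$ members. Let $\cA$ be the set of letters whose index occurs in this family. Then $\card(\cA)\leq4d^2$, and (G2) follows from maximality. \qed

\begin{Lemma}\label{dichotomy}
Assume that $U_1,\ldots,U_m$ are in general position and that $2m>N+1$. There exist $\eta\in\,]0,1]$ and, for each $h\in G$, a set $\cA(h)\subset S_*$ of at most $N$ letters, such that the following holds for $k$ large. For all $h\in G$ and all $s,s'\in S_*\setminus\cA(h)$:
\begin{itemize}
\item[(a)] either $|\ell_s(hv_{s'})|\geq\eta\|h\|$, or $s'=s^{-1}$ and $s$ is regular for $h$ in the sense of \eqref{regular};
\item[(b)] $\|hv_s\|\geq\eta\|h\|$ and $\|\ell_sh\|\geq\eta\|h\|$.
\end{itemize}
\end{Lemma}

\noindent{\bf Proof of Lemma \ref{dichotomy}.} The set of matrices of norm $1$ is compact. Near each of its points, the forms $M\mapsto\ell_s(Mv_{s'})$ that do not vanish at that point stay bounded away from $0$. We use (G2) at the non-scalar points and (G1) at $\pm\Id$, and we extract a finite cover. This gives $\eta_1>0$ such that every matrix $M$ of norm $1$ has one of the following two properties:
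\begin{itemize}
\item[(P1)] there is a set $\cA_M$ of at most $N$ letters such that $|\ell_s(Mv_{s'})|\geq\eta_1$ for all $s,s'\in S_*\setminus\cA_M$;
\item[(P2)] $\|M\mp\Id\|\leq1/2$ for one choice of sign, and $|\ell_s(Mv_{s'})|\geq\eta_1$ whenever $s'\neq s^{-1}$.
\end{itemize}
A traceless matrix $M$ of norm $1$ has property (P1), because $\|M\mp\Id\|\geq d^{-1}|{\rm tr}(M\mp\Id)|=1$.

Let $h\in G$ and $M=h/\|h\|$. If $M$ has property (P1), put $\cA(h)=\cA_M$. The first alternative in (a) then holds for any $\eta\leq\eta_1$.

Otherwise $M$ has property (P2), and the first alternative holds whenever $s'\neq s^{-1}$. Moreover $\|h\|\,\|h^{-1}\|=\|M^{-1}\|\leq2$, and both factors are at least $1$. So $\|h\|\leq2$ and $\|h^{-1}\|\leq2$. If $h^0=0$, every letter is regular for $h$, and we put $\cA(h)=\emptyset$. If $h^0\neq0$, we put $\cA(h)=\cA_{h^0/\|h^0\|}$. When neither $s$ nor $s^{-1}$ belongs to this set, \eqref{leading} gives
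\[
\|sh^0s^{-1}\|\geq\big(\eta_1\|v_s\|\,\|\ell_{s^{-1}}\|\,\lambda^2-C\lambda\big)\|h^0\|\,.
\]
Thus $s$ is regular for $h$, provided that $\eta$ is small enough and $k$ is large. This proves (a).

For (b), choose $s'\in S_*$ outside $\cA(h)\cup\{s^{-1}\}$. In both cases above, $|\ell_{s'}(hv_s)|$ and $|\ell_s(hv_{s'})|$ are at least $\eta_1\|h\|$. This gives (b), after decreasing $\eta$ if necessary. \qed

\medskip

The last lemma is a standard form of the ping-pong argument. It holds over $\R$ with the euclidean norm, and over $\Q_5$ with the supremum norm.

\begin{Lemma}\label{chain}
Let $C\geq1$, $\eta\in\,]0,1]$ and $p\geq1$. For $1\leq j\leq p$, let $x_j=\beta_j(v_j\ell_j+E_j)$, where $\beta_j$ is a non-zero scalar, $\|v_j\|\leq C$, $\|\ell_j\|\leq C$ and $\|E_j\|\leq\eta^2/(8C^2)$. Let $h_0,\ldots,h_p$ be non-zero matrices such that
\[
\|h_0v_1\|\geq\eta\|h_0\|\,,\qquad|\ell_j(h_jv_{j+1})|\geq\eta\|h_j\|\quad(1\leq j<p),\qquad\|\ell_ph_p\|\geq\eta\|h_p\|\,.
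\]
Then
\[
\|h_0x_1h_1\cdots x_ph_p\|\geq(\eta/2)^{p+1}\prod_{j=1}^p|\beta_j|\,\prod_{j=0}^p\|h_j\|\,.
\]
\end{Lemma}

\noindent{\bf Proof of Lemma \ref{chain}.} By homogeneity, we may assume that $\beta_j=1$ and $\|h_j\|=1$ for all $j$. If a vector $z$ satisfies $\|z\|\leq2C$ and $|\ell_j(z)|\geq\eta/2$, then
\beq\label{onestep}
x_jz=\ell_j(z)\,(v_j+\xi)\qquad\text{with}\quad\|\xi\|\leq\frac{2C\|E_j\|}{\eta/2}\leq\frac\eta{2C}\,.
\eeq
Choose a unit vector $y$ such that $|\ell_p(h_py)|\geq\eta$. We claim that, for $1\leq j\leq p$,
\[
x_jh_j\cdots x_ph_py=a_j(v_j+\xi_j)\qquad\text{with}\quad|a_j|\geq(\eta/2)^{p-j+1}\quad\text{and}\quad\|\xi_j\|\leq\frac\eta{2C}\,.
\]
For $j=p$, apply \eqref{onestep} to $z=h_py$. To pass from $j+1$ to $j$, apply it to $z=h_j(v_{j+1}+\xi_{j+1})$, which satisfies $\|z\|\leq2C$ and $|\ell_j(z)|\geq\eta-\eta/2$. Finally $\|h_0(v_1+\xi_1)\|\geq\eta/2$, and the lemma follows. \qed

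\end{document}
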